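\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rmk}[Thm]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}
\def\cM{\mathcal M}\def\cR{\mathcal R}\def\cS{\mathcal S}
\def\eps{\varepsilon}\def\d{\partial}\def\indc{\mathbf 1}
\def\la{\langle}\def\ra{\rangle}\def\zz{\zeta^{(2)}}
\def\In{^{\rm in}}\def\Out{^{\rm out}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The KPZ equation for hard spheres]{Derivation at equilibrium of the KPZ equation for a hard sphere gas in a thin tube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider deterministic hard spheres at equilibrium, in the Boltzmann--Grad scaling, in a periodic tube whose width is $\kappa$ diameters. We let the diameter tend to zero and then $\kappa$ tend to infinity. Observed over $\kappa^2$ mean free paths and $\kappa^4$ mean free times, the fluctuations of the two sound modes converge to independent stationary solutions of the stochastic Burgers (KPZ) equation, while the heat and shear modes remain Gaussian. The coefficients are those predicted by nonlinear fluctuating hydrodynamics. The proof combines an equidistribution theorem for the transverse positions with a second order Boltzmann--Gibbs principle based on free transport.
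\end{abstract}

\maketitle

\section{Introduction}

In this paper, we show that the equilibrium fluctuations of a hard sphere gas in a long and thin tube are governed at large times by the stochastic Burgers equation, which is the spatial derivative of the Kardar--Parisi--Zhang (KPZ) equation. The dynamics contains no noise and no disorder, and the limit is not Gaussian.

Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS2} proved that, at low density, equilibrium fluctuations follow a linear stochastic equation on any fixed interval of kinetic time. Fluctuations also act on themselves through the nonlinearity of the Euler equations. In a one-dimensional geometry this effect is expected to dominate eventually, and to lead to the KPZ universality class \cite{FNS,NR,vB,Sp}. We identify the time scale on which this happens and derive the equation which then takes over.

\subsection{The model}
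Identical spheres of unit mass and diameter $\eps$ move in the periodic box
$$
(\R/\kappa^6\Z)\times(\R/\kappa\eps\Z)^2 ,
$$
where $\kappa$ is a large parameter. Positions are written $(x,y)$ and velocities $v=(u,w)$, where $x$ and $u$ are the components along the tube. The spheres move in straight lines. When two of them touch, their velocities become $v_i-((v_i-v_j)\cdot\omega)\omega$ and $v_j+((v_i-v_j)\cdot\omega)\omega$, where $\omega$ is the unit vector joining the centers. This defines a flow for almost every initial configuration \cite{Ale}.

The initial configuration is drawn from the grand canonical equilibrium measure in the Boltzmann--Grad scaling. This is the Poisson process of intensity
$$
\eps^{-2}\cM(v)\,dx\,dy\,dv,\qquad \cM(v):=(2\pi)^{-3/2}e^{-|v|^2/2},
$$
conditioned on the absence of overlaps. It is invariant under the flow. The mean free path and the mean free time are of order one, and the number of spheres per unit length is asymptotically
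$$n:=\kappa^2 .$$

Given $v,v_*\in\R^3$ and $\sigma'\in\mathbb S^2$, we set
\begin{equation}\label{scatt}
g:=v-v_*,\quad \sigma:=\frac g{|g|},\quad g':=|g|\sigma',\quad v':=\frac{v+v_*+g'}2,\quad v_*':=\frac{v+v_*-g'}2 ,
\end{equation}
and $\Delta a:=a(v')+a(v_*')-a(v)-a(v_*)$. The index $1$ in $g_1,\sigma_1$ refers to the component along the tube. The linearized collision operator is the nonnegative operator on $L^2(\cM dv)$ given by
$$
La(v):=-\frac14\int |g|\,\Delta a\;\cM(v_*)\,d\sigma'dv_* .
$$
Its kernel has the orthonormal basis formed by the two sound modes, the heat mode and the two shear modes:
$$
e_\pm:=\frac1{\sqrt2}\Big(\frac{|v|^2}{\sqrt{15}}\pm u\Big),\qquad e_0:=\frac{|v|^2-5}{\sqrt{10}},\qquad e_1:=w_1,\qquad e_2:=w_2 .
$$
Their speeds are $c_\pm:=\pm\sqrt{5/3}$ and $c_0=c_1=c_2:=0$. The currents $j_\alpha:=(u-c_\alpha)e_\alpha$ are orthogonal to $\ker L$, and we define
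\begin{equation}\label{coeff}
\chi_\alpha:=L^{-1}j_\alpha,\qquad D_\alpha:=\la j_\alpha,\chi_\alpha\ra,\qquad \lambda_\alpha:=\tfrac12\la j_\alpha,e_\alpha^2\ra .
\end{equation}
Thus $D_1=D_2$ and $D_0$ are the Chapman--Enskog viscosity and thermal diffusivity, and $D_\pm=(2D_1+D_0)/3$. Gaussian integration gives $\int ue_+^3\cM=10/2^{3/2}$ and $c_+\int e_+^3\cM=22/(3\cdot2^{3/2})$. Together with parity in $u$, this yields
$$
\lambda_\pm=\pm\sqrt2/3,\qquad \lambda_0=\lambda_1=\lambda_2=0 .
$$

\subsection{State of the art}
Lanford \cite{La} derived the Boltzmann equation from hard spheres for short times. At equilibrium, the covariance of the fluctuation field was shown to converge for all kinetic times in \cite{BGSS1}, and the whole field in \cite{BGSS2}. The linear fluctuating Stokes--Fourier equations follow when the Knudsen number vanishes slowly enough \cite{BGSS3}. Out of equilibrium, Deng, Hani and Ma \cite{DHM1,DHM2} extended Lanford's theorem to the lifespan of a regular solution and deduced fluid equations. A central limit theorem on that lifespan is given in \cite{OAI}. In all these works the limiting fluctuations, when they are considered, are Gaussian.

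Nonlinear fluctuating hydrodynamics \cite{vB,Sp} predicts that each sound mode of a one-dimensional fluid obeys a stochastic Burgers equation, so that the sound peaks spread like $t^{2/3}$. The crossover from diffusive to anomalous behavior in a gas is studied at a physical level in \cite{MCKM}. Rigorous derivations of this equation go back to Bertini and Giacomin \cite{BG}, and a general method is provided by the energy solutions of \cite{GJ,GuJ,GP}. Systems with several conservation laws are treated in \cite{ABGS,CGMO}. The closest result is due to Hayashi and Olla \cite{HO}, who obtain two uncoupled Burgers equations for the sound modes of a weakly anharmonic chain with random exchanges of momenta. In these derivations the noise is part of the microscopic dynamics. We are not aware of such a result for hard spheres.

\subsection{Statement of the result}
We observe each mode in its own frame, on the length scale $n$ and the time scale $n^2$. For $\varphi$ in the Schwartz space $\cS(\R)$, periodized with period $n^2$, we set
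\begin{equation}\label{field}
Y^{\eps,\kappa}_{\alpha,\tau}(\varphi):=\frac1n\Big(\sum_i\varphi\Big(\frac{x_i(t)-c_\alpha t}n\Big)e_\alpha(v_i(t))-n^2\int\varphi\int e_\alpha\cM\Big),\qquad t=n^2\tau .
\end{equation}
Let $Y_\alpha$, $\alpha\in\{+,-,0,1,2\}$, be independent stationary solutions on $\R$ of
\begin{equation}\label{SBE}
\d_\tau Y_\alpha=D_\alpha\,\d_X^2Y_\alpha-\lambda_\alpha\,\d_X(Y_\alpha^2)+\sqrt{2D_\alpha}\;\d_X\dot W_\alpha ,
\end{equation}
where $\dot W_\alpha$ is a space-time white noise and $Y_{\alpha,0}$ is a standard white noise. For the sound modes we mean the Cole--Hopf solution. The other three modes are Ornstein--Uhlenbeck processes.

We fix $T>0$ and finitely many pairs $(\alpha,\varphi)$. We denote by $\dist$ the bounded Lipschitz distance between the laws of the corresponding vector-valued processes, in the Skorokhod space on $[0,T]$.

\begin{Thm}[{\bf Convergence to the stochastic Burgers equation}]\label{main}
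For the hard sphere gas at equilibrium,
$$
\lim_{\kappa\to\infty}\ \limsup_{\eps\to0}\ \dist\big(Y^{\eps,\kappa},Y\big)=0 .
$$
In particular, there is $\eps_0(\kappa)>0$ such that $Y^{\eps,\kappa}$ converges in law to $Y$ whenever $\kappa\to\infty$ with $\eps\le\eps_0(\kappa)$.
\end{Thm}

\begin{Cor}[{\bf Superdiffusive sound peaks}]\label{cor}
In the same limit, for $\varphi,\tilde\varphi\in C_c^\infty(\R)$,
$$
\E\big[Y^{\eps,\kappa}_{\pm,\tau}(\varphi)\,Y^{\eps,\kappa}_{\pm,0}(\tilde\varphi)\big]\longrightarrow\iint\varphi(X+X')\tilde\varphi(X')\,dX'\,S(\tau,dX) .
$$
Here $S(\tau,\cdot)$ is a symmetric probability measure, and for $1\le p<3$ and large $\tau$,
$$
C_p^{-1}\tau^{2p/3}\le\int|X|^pS(\tau,dX)\le C_p\,\tau^{2p/3}.
$$
\end{Cor}

The linear theory would give a Gaussian peak of variance $2D_\pm\tau$. It therefore fails after $n^2$ mean free times. At large $\tau$, the height function associated with $Y_\pm$ has Baik--Rains fluctuations of order $\tau^{1/3}$ \cite{BCFV}.

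\begin{Rmk}
The order of the limits is a real restriction. The proof gives no explicit value for $\eps_0(\kappa)$, and the tube is much thinner than the mean free path. We prove nothing at fixed volume fraction, nor about the heat mode on the longer time scale where it should become anomalous.
\end{Rmk}

The proof is outlined in Section~\ref{strategy}, where it is reduced to two propositions. The first compares the spheres with a one-dimensional Markov gas, and is proved in Sections~\ref{geom} and~\ref{equi}. The second gives the scaling limit of that gas, and is proved in Sections~\ref{cross} to~\ref{principal}.

\section{Elements of strategy}\label{strategy}

\subsection{Encounters of two spheres}
Two spheres can interact only while their longitudinal distance is at most $\eps$. After division by $\eps$, their relative position follows a billiard in $\R^3$, outside the unit balls centered on the planar lattice $\{0\}\times\kappa\Z^2$. An incoming line is described by its direction $\sigma$ and by its {\it phase} $\theta\in\T_\kappa:=(\R/\kappa\Z)^2$, which is the point where it meets the plane of the lattice. Note that $|\T_\kappa|=n$. The line either passes untouched, or is {\it deflected} to a direction $\sigma'$ after one or several reflections.

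We call $(\sigma,\theta)$ {\it exceptional} in the following cases: the trajectory has a tangency; it has infinitely many reflections; or it is deflected and one of its straight pieces has a direction whose first component is less than $n^{-8}$ in absolute value.

\begin{Lem}\label{kernel}
Let $\kappa$ be large. The exceptional set has measure at most $Cn^{-8}$ for $|\sigma_1|\,d\sigma d\theta$. On the deflected, non-exceptional phases, $\theta\mapsto\sigma'$ is a local analytic diffeomorphism. It maps $d\theta$ to a measure $|\sigma_1|^{-1}b_n(\sigma,\sigma')d\sigma'$, where
\begin{equation}\label{bn}
\begin{gathered}
b_n(\sigma,\sigma')=b_n(\sigma',\sigma)=b_n(-\sigma,-\sigma'),\qquad b_n\le\frac14+C\frac{\log n}n,\\
b_n\ge\frac14\ \text{ if }\ |\sigma_1|,|\sigma_1'|\ge\frac4\kappa,\qquad b_n=0\ \text{ if }\ \min(|\sigma_1|,|\sigma'_1|)<n^{-8}.
\end{gathered}
\end{equation}
\end{Lem}

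If the phase is uniform and exceptional phases are counted as not deflected, the outgoing direction has law
$$
P(\sigma,d\sigma'):=(1-p(\sigma))\,\delta_\sigma(d\sigma')+\frac{b_n(\sigma,\sigma')}{n|\sigma_1|}\,d\sigma',\qquad p(\sigma):=\int\frac{b_n(\sigma,\sigma')}{n|\sigma_1|}d\sigma' .
$$
The operator $P$ is a self-adjoint contraction of $L^2(|\sigma_1|d\sigma)$. By \eqref{bn} and the Cauchy--Schwarz inequality,
$$
\int aPa\,|\sigma_1|d\sigma\ge-\frac Cn\Big(\int_{|\sigma_1|\ge n^{-8}}|a|\,d\sigma\Big)^2\ge-C\frac{\log n}n\int a^2|\sigma_1|d\sigma .
$$
Hence, for large $n$,
\begin{equation}\label{lazy}
P\ge-1/2 .
\end{equation}

\subsection{A one-dimensional Markov gas}
We use the variables $X=x/n\in\R/n^2\Z$ and $\tau=t/n^2$. The {\it Markov gas} starts from a Poisson process of intensity $n^2dX\cM(v)dv$, and its particles move according to $\dot X_i=nu_i$. When two particles have the same position we speak of a {\it crossing}. A direction $\sigma'$ is then drawn from $P(\sigma,\cdot)$ and the velocities are changed by \eqref{scatt}.

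This rule preserves the flux measure $|g_1|\cM(v)\cM(v_*)dvdv_*$, so the usual argument for billiards applies. Kill the process at a simultaneous crossing or at an accumulation of crossings. By induction on the number of crossings, its law at any time is bounded by the Poisson law. The expected number of crossings is thus finite and the process is almost surely never killed. It is therefore stationary. By the symmetry of $b_n$, the time-reversed process is the same gas with $\dot X_i=-nu_i$.

Let $Y^n$ be the field \eqref{field} of the Markov gas.

\begin{Prop}\label{markov}
For large $\kappa$, $\ \limsup_{\eps\to0}\dist(Y^{\eps,\kappa},Y^n)\le C_Tn^{-2}$.
\end{Prop}

\begin{Prop}\label{kpz}
As $n\to\infty$, $(Y^n_\alpha)_\alpha$ converges in law to $(Y_\alpha)_\alpha$ in $C([0,T];\cS'(\R))^5$.
\end{Prop}

Theorem~\ref{main} follows from these two statements. At fixed $\kappa$, the equilibrium measure is a Poisson law conditioned on an event whose probability tends to one. The fourth moments of \eqref{field} are therefore bounded and the covariances converge. Corollary~\ref{cor} then follows from the results of Bal\'azs, Quastel and Sepp\"al\"ainen \cite{BQS}, who showed that the covariance of the stationary Cole--Hopf solution has the stated form and moments.

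Passing through a Markov process is in the spirit of the program for rarely interacting billiards \cite{BGNST}. One-dimensional gases with random collisions at crossings have been used as models for the Boltzmann--Grad limit, see \cite{CP,Rez}.

\subsection{The origin of the nonlinear term}
In Sections~\ref{cross} to~\ref{principal} we fix one of the speeds $c=c_\alpha$ and work in the frame where $\dot X_i=n(u_i-c)$. The process $Z_\tau=(z_i(\tau))_i$, with $z=(X,v)$, is still Markov and stationary. Integrals, scalar products and norms are taken with respect to $dX$ and $\cM dv$ in each variable. Test functions are periodized, which changes their norms by $o(1)$. Constants $C$ may depend on $T$ and on the test functions.

For functions of one and two variables, the latter being symmetrized, we set
$$
\begin{aligned}
\zeta(f)&:=\frac1n\Big(\sum_if(z_i)-n^2\!\int f\Big),\\
\zz(f)&:=\frac1{n^2}\sum_{i\ne j}f(z_i,z_j)-2\sum_i\int f(z_i,\cdot)+n^2\!\iint f .
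\end{aligned}
$$
Under the Poisson law, $\E\zeta(f)^2=\|f\|^2$, $\ \E\zeta(f)^4=3\|f\|^4+n^{-2}\int f^4$ and $\E\zz(f)^2\le2\|f\|^2$. Moreover
\begin{equation}\label{wick}
\zz(f\otimes\tilde f)=\zeta(f)\zeta(\tilde f)-\la f,\tilde f\ra-n^{-1}\zeta(f\tilde f).
\end{equation}
Since $e_\alpha$ is conserved at crossings, $Y^n_{\alpha,\tau}(\varphi)=\zeta_\tau(\varphi e_\alpha)$ satisfies
\begin{equation}\label{cons}
Y^n_{\alpha,\tau}(\varphi)-Y^n_{\alpha,0}(\varphi)=n\int_0^\tau\zeta(\varphi'j_\alpha) .
\end{equation}
Here and below $\int_0^\tau$ is the time integral along the process. Because of the factor $n$, the current has to be computed to second order. The classical method \cite{GJ} uses a spectral gap of the noise in boxes. None is available here, since the noise acts only when two positions coincide.

We use free transport instead. A sum over crossings is the jump part of a two-body observable which is discontinuous on the diagonal. Differentiating this observable shows that the sum is close to the time integral of $2n\zeta$ plus a quadratic term smoothed at a macroscopic scale $\eta$. For a suitable summand, the linear term is exactly the current, and the sum over crossings is exactly a forward plus a backward martingale. The quadratic term becomes the Burgers nonlinearity.

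The observable is a variant of Bony's functional \cite{Bony}, and related correctors appear in \cite{Rez}. The use of martingales in both time directions comes from \cite{LZ,GuJ}.

\section{Sums over crossings}\label{cross}

\subsection{Forward and backward martingales}
A crossing is described by its position $X$, the incoming velocities $v,v_*$, the direction $\sigma'$ and the configuration $\tilde Z$ of the other particles. All functions of a crossing are assumed invariant under the exchange of the two particles. We write $\sum_\tau$ for the sum over the crossings in $[0,\tau]$. By stationarity and Mecke's formula,
\begin{equation}\label{campbell}
\E\sum\nolimits_\tau A=\frac{n^5\tau}2\int|g_1|\,\E[A]\;P(\sigma,d\sigma')\,\cM(v)\cM(v_*)\,dv\,dv_*\,dX ,
\end{equation}
where $\tilde Z$ is Poisson on the right-hand side. If $A$ vanishes in the absence of deflection, $n|g_1|P(\sigma,d\sigma')$ can be replaced by $|g|b_nd\sigma'$.

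If $A$ does not depend on $\sigma'$, we denote by $A\In$ and $A\Out$ its values at the incoming and outgoing velocities, and set $\Delta A:=A\Out-A\In$. The operator $P$ acts on $A$ through $\sigma$, with $v+v_*$ and $|g|$ fixed. A function $q$ of the crossing is {\it odd} if it changes sign when $\sigma$ and $\sigma'$ are exchanged. We then set $\bar q:=\int q\,P(\sigma,d\sigma')$ and
$$
M^+_\tau(q):=\sum\nolimits_\tau(q-\bar q\In),\qquad M^-_\tau(q):=\sum\nolimits_\tau(-q-\bar q\Out).
$$
The state just after a crossing determines the time and the incoming data of the next one. Hence $M^+$ is a martingale. Likewise $\tau\mapsto M^-_T-M^-_{T-\tau}$ is a martingale for the reversed process. In both cases $\E M^\pm_\tau(q)^2\le\E\sum_\tau q^2$. From the definitions,
\begin{align}
(M^+_\tau+M^-_\tau)(q)&=-\sum\nolimits_\tau(\bar q\In+\bar q\Out),\label{sum}\\
(M^+_\tau-M^-_\tau)(\Delta A)&=\sum\nolimits_\tau\Delta\big((1+P)A\big).\label{diff}
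\end{align}

\begin{Lem}\label{ito}
If $\E\sum_\tau (A\In)^2<\infty$, then $\ \E\big(\sum_\tau\Delta A\big)^2\le16\,\E\sum_\tau(\Delta A)^2$.
\end{Lem}
\begin{proof}
By \eqref{campbell}, $\E\sum_\tau(\Delta A)^2$ is an integral of the quadratic form of $1-P$. By \eqref{lazy}, replacing $A$ with $(1+P)^{-1}A$ multiplies it by at most $4$. It remains to apply \eqref{diff} to $(1+P)^{-1}A$.
\end{proof}

When $q$ depends only on $(v,v_*,\sigma')$ we set
$$
m^\pm(\psi,q):=M^\pm\big(n^{-2}\psi(X)q\big),\qquad \la q,\tilde q\ra_*:=\frac18\int|g|\,q\tilde q\,\cM(v)\cM(v_*)\,d\sigma'dv\,dv_* .
$$
With $\la v\ra:=1+|v|$, we have for large $n$
\begin{equation}\label{mbound}
\E\, m^\pm_\tau(\psi,q)^2\le2\tau\|\psi\|^2\|q\|_*^2,\qquad \|\Delta a\|_*^2=2\la a,La\ra\le C\|\la v\ra^{1/2}a\|^2 .
\end{equation}

\subsection{Delocalizing the crossings}
Let $\rho$ be a smooth even probability density supported in $[-\frac12,\frac12]$, and $\rho_\eta:=\eta^{-1}\rho(\cdot/\eta)$ for $\eta\le1$. Write $\bar X=(X+X_*)/2$ and $r=X-X_*$. Given $\phi\in\cS(\R)$, we use one of the two kernels
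\begin{equation}\label{R}
R=\phi(\bar X)\rho_\eta(r)\qquad\text{or}\qquad R=\int\phi(X')\rho_\eta(X-X')\rho_\eta(X_*-X')\,dX' ,
\end{equation}
and we set $\psi(\bar X):=\int R\,dr$. In the first case $\psi=\phi$. In the second $\psi=\phi*\tilde\rho_\eta$, where $\tilde\rho_\eta$ is the law of the midpoint of two independent points of law $\rho_\eta$. Both kernels are even in $r$ and supported in $|r|\le\eta$, and $\|R\|^2\le C/\eta$.

For a symmetric function $H(v,v_*)$ we set
$$
\bar H(v):=\int H\cM(v_*)dv_*,\qquad \la H\ra:=\int\bar H\cM dv,\qquad N(H):=\big\|(\la v\ra+\la v_*\ra)H/g_1\big\| .
$$

\begin{Prop}\label{deloc}
If $N(H)<\infty$ and $\tau\le T$, then
$$
\frac1{n^3}\sum\nolimits_\tau\psi\Big[\Big(\frac H{|g_1|}\Big)\In+\Big(\frac H{|g_1|}\Big)\Out\Big]
=n^2\tau\la H\ra\!\int\!\psi+\int_0^\tau\big(2n\,\zeta(\psi\bar H)+\zz(RH)\big)+\cR ,
$$
with $\E\cR^2\le C\eta N(H)^2(\tau+n^{-2})$.
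\end{Prop}

\begin{proof}
Let $\Theta(\bar X,r):=\psi(\bar X)\indc_{r>0}-\int_{-\infty}^rR\,dr'$. This function is odd in $r$ and supported in $|r|\le\eta$. Its one-sided limits at $r=0$ are $\pm\psi/2$, and $\|\Theta\|^2+\|\d_{\bar X}\Theta\|^2\le C\eta$. Consider the symmetric function and the observable
$$
f:=\frac{\Theta H}{ng_1},\qquad F:=\zz(f),\qquad \E F^2\le C\eta N(H)^2n^{-2}.
$$
In the sense of distributions,
$$
n\big((u-c)\d_X+(u_*-c)\d_{X_*}\big)f=\psi\,\delta(r)H-RH+f_1,
$$
where $f_1:=(\frac{u+u_*}2-c)\,\d_{\bar X}\Theta\,H/g_1$ satisfies $\|f_1\|^2\le C\eta N(H)^2$.

Between crossings, the Dirac mass does not contribute to the derivative of the double sum in $F$. It does contribute to the derivative of $\int f(z_i,\cdot)$, through the term $\psi(X_i)\bar H(v_i)$. Since also $\iint(f_1-RH)=-\la H\ra\int\psi$, we find
$$
\frac{dF}{d\tau}=\zz(f_1-RH)-2n\,\zeta(\psi\bar H)-n^2\la H\ra\int\psi .
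$$

Near a crossing of $z$ and $z_*$, let $\tilde\zeta,\tilde\zeta^{(2)}$ be the fields of $\tilde Z$. Then
$$
F=\tilde\zeta^{(2)}(f)+A+2n^{-2}f(z,z_*),\qquad A:=2n^{-1}\big(\tilde\zeta(f(z,\cdot))+\tilde\zeta(f(z_*,\cdot))\big).
$$
The product $rg_1$ is negative before the crossing and positive after it. The jump of $2n^{-2}f(z,z_*)$ is therefore the summand in the statement. The first term is continuous and the second jumps by $\Delta A$. This proves the identity, with
$$
\cR=F_\tau-F_0-\int_0^\tau\zz(f_1)-\sum\nolimits_\tau\Delta A .
$$
Finally, \eqref{campbell} and \eqref{bn} give
$$
\E\sum\nolimits_\tau(\Delta A)^2\le C\tau n^4\,n^{-2}\iint\la v\ra f^2\le C\tau\eta N(H)^2 ,
$$
and we conclude by Lemma~\ref{ito}.
\end{proof}

\subsection{Convergence of the martingales}

\begin{Lem}\label{clt}
Let $q,\tilde q$ be odd, with finite norms $\|\cdot\|_*$, and let $\delta>0$. Uniformly for $\delta n^{-2}\le\tau\le T$, the predictable bracket of $m^+(\psi,q)$ and $m^+(\tilde\psi,\tilde q)$ equals
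$$
\tau\la\psi,\tilde\psi\ra\la q,\tilde q\ra_*+o(\tau)\quad\text{in }L^1 .
$$
These martingales converge jointly to Brownian motions with this covariance. Those built in frames with different speeds are asymptotically independent. The same holds for $m^-$ in reversed time.
\end{Lem}

\begin{proof}
We first claim that for every symmetric $H\in L^1$,
\begin{equation}\label{lln}
n^{-5}\sum\nolimits_\tau\psi\,(H/|g_1|)\In=\tfrac12\tau\la H\ra\int\psi+o(\tau)\quad\text{in }L^1 .
\end{equation}
By \eqref{campbell}, the left-hand side has $L^1$ norm at most $C\tau\|H\|_{L^1}$. We may therefore assume that $H/g_1$ is bounded. The incoming and outgoing values differ only at deflections, so exchanging them costs $O(\tau/n)$. The claim then follows from Proposition~\ref{deloc} with $\eta=1$, divided by $n^2$.

By \eqref{mbound} and Doob's inequality we may assume $q,\tilde q$ bounded. The bracket is
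$$
n^{-4}\sum\nolimits_\tau\psi\tilde\psi\,\big(\overline{q\tilde q}-\bar q\,\bar{\tilde q}\big)\In,\qquad \overline{q\tilde q}=\frac{|g|}{n|g_1|}\int b_nq\tilde q\,d\sigma' .
$$
Since $b_n\to1/4$ boundedly and almost everywhere, \eqref{lln} gives the limit of the first term. The second has mean at most $C\tau\int|g|\,p(\sigma)\cM(v)\cM(v_*)dvdv_*=o(\tau)$. The jumps are $O(n^{-2})$, so the martingale central limit theorem \cite[Theorem 7.1.4]{EK} applies.

For two frames with speeds $c\neq\tilde c$, the mean total variation of the bracket is at most $C\int_0^T\!\int|\psi(X-cn\tau)\tilde\psi(X-\tilde cn\tau)|dXd\tau$. This tends to zero, because the circle has length $n^2\gg n$.
\end{proof}

\section{Decomposition of the currents}\label{currents}

\subsection{A truncated collision operator}
Proposition~\ref{deloc} requires $H$ to vanish where $g_1=0$. We therefore discard the collisions with a small longitudinal relative velocity, as is classical for the one-dimensional Boltzmann equation \cite{Cer}. For $s>0$, let $\indc_s$ be the indicator function of $\{|g_1|\ge s,\ |g'_1|\ge s\}$, and set
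$$
H_s[a]:=-\frac{|g|}4\int\indc_s\,\Delta a\,d\sigma',\qquad L_sa:=\overline{H_s[a]} .
$$
Let $\mathcal W$ be the space of functions $a(v)$ such that $\la v\ra^ka\in L^2$ for all $k$. If $a\in\mathcal W$ then $N(H_s[a])<\infty$. By the symmetry of $\indc_s$, the function $H_s[a]$ has zero mean in $\sigma$ when $v+v_*$ and $|g|$ are fixed. It is thus orthogonal to $(e_\beta(v)+e_\beta(v_*))(e_\gamma(v)+e_\gamma(v_*))$, and expanding this product gives
\begin{equation}\label{proj}
\la H_s[a],e_\beta\otimes e_\gamma\ra=-\la L_sa,e_\beta e_\gamma\ra .
\end{equation}

\begin{Lem}\label{Ls}
There is $s_0>0$ such that, for $s\le s_0$, the equation $L_s\chi^s_\alpha=j_\alpha$ has a solution in $\mathcal W$, and $\|\la v\ra^{1/2}(\chi_\alpha^s-\chi_\alpha)\|\to0$ as $s\to0$.
\end{Lem}

\begin{proof}
We use two classical facts \cite{Grad,CIP}. First, $\la a,La\ra\ge C^{-1}\|\la v\ra^{1/2}a\|^2$ on $(\ker L)^\perp$. Second, the operator
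$$
Ka:=\frac14\int|g|\,\big(a(v')+a(v_*')+a(v_*)\big)\cM(v_*)\,d\sigma'dv_*
$$
is bounded on $L^2(\la v\ra^k\cM dv)$ for every $k$.

Since $\int|g|(1-\indc_s)\cM(v_*)d\sigma'dv_*\le Cs\la v\ra$, we have
\begin{equation}\label{trunc}
0\le2\la a,(L-L_s)a\ra=\|(1-\indc_s)\Delta a\|_*^2\le Cs\|\la v\ra^{1/2}a\|^2 .
\end{equation}
For small $s$, the Lax--Milgram theorem on $(\ker L)^\perp$ gives existence and convergence. The truncated collision frequency is still bounded below by $C^{-1}\la v\ra$. Hence $\la v\ra|\chi^s_\alpha|\le C(|j_\alpha|+K|\chi^s_\alpha|)$, and $\chi^s_\alpha\in\mathcal W$ by iteration.
\end{proof}

\subsection{The second order expansion}

\begin{Prop}\label{expansion}
Let $a\in\mathcal W$, $s\le s_0$, $1/n\le\eta\le1$ and $\tau\le T$, and let $R,\psi$ be as in \eqref{R}. There are odd functions $q_n$, depending only on $n,s,a$ and converging to $\indc_s\Delta a$ for $\|\cdot\|_*$, such that
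\begin{equation}\label{exp1}
n\int_0^\tau\zeta(\psi L_sa)=\frac12(m^+_\tau+m^-_\tau)(\psi,q_n)-\frac12\int_0^\tau\zz(RH_s[a])+\cR ,
\end{equation}
with $\E\cR^2\le C_{s,a}\,\eta(\tau+n^{-2})$. Moreover, for both signs,
\begin{equation}\label{exp2}
\begin{aligned}
n\int_0^\tau\zeta(\psi L_sa)={}&m^\pm_\tau(\psi,\Delta a)\pm\int_0^\tau\zeta\big(\psi'(u-c)a\big)\mp\frac{\zeta_\tau(\psi a)-\zeta_0(\psi a)}n\\
&-\frac12\int_0^\tau\zz(RH_s[a])+\cR^\pm ,
\end{aligned}
\end{equation}
where
$$
\E(\cR^\pm)^2\le\big(Cs\|\la v\ra^{1/2}a\|^2+o(1)\big)\tau+C_{s,a}\,\eta(\tau+n^{-2}).
$$
Here $o(1)$ tends to zero as $n\to\infty$ for fixed $s$ and $a$, uniformly in $\tau$ and $\eta$.
\end{Prop}

\begin{proof}
Set
$$
q_n:=\frac{\Delta a}{4b_n}\,\indc_s\,\indc_{|g|\le\kappa s/4} .
$$
On its support we have $|\sigma_1|,|\sigma'_1|\ge4/\kappa$, so that $b_n\ge1/4$. Thus $|q_n|\le|\Delta a|$, and $q_n\to\indc_s\Delta a$ by dominated convergence. Furthermore
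$$
\bar q_n=-\frac{H}{n|g_1|},\qquad H:=\indc_{|g|\le\kappa s/4}\,H_s[a],\qquad \la H\ra=0 .
$$
By \eqref{sum}, the left-hand side in Proposition~\ref{deloc} equals $(m^+_\tau+m^-_\tau)(\psi,q_n)$. Since $a\in\mathcal W$, the norm $\|H-H_s[a]\|$ is smaller than any power of $1/n$. This proves \eqref{exp1}.

Next, let $A:=n^{-2}\psi(X)(a(v)+a(v_*))$. Following $\zeta(\psi a)$ along the trajectory and using \eqref{diff}, we get
\begin{equation}\label{jumps}
\begin{aligned}
\frac{\zeta_\tau(\psi a)-\zeta_0(\psi a)}n-\int_0^\tau\zeta\big(\psi'(u-c)a\big)&=\sum\nolimits_\tau\Delta A\\
&=\frac12(m^+_\tau-m^-_\tau)(\psi,\Delta a)+\frac12\sum\nolimits_\tau\Delta\big((1-P)A\big).
\end{aligned}
\end{equation}
We claim that the last sum has second moment $o(1)\tau$. By Lemma~\ref{ito} and $\|1-P\|\le2$, this moment is at most $C\tau\|\Delta a\|_*^2$. By density we may thus assume $a$ bounded. Then $|(1-P)A|\le Cn^{-2}|\psi|\,p(\sigma)$, where $p\le1$ and $p\to0$ almost everywhere. The claim follows from Lemma~\ref{ito} and \eqref{campbell}.

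In \eqref{exp1} we now replace $q_n$ by $\Delta a$, at a cost controlled by \eqref{mbound} and \eqref{trunc}. Adding or subtracting \eqref{jumps} gives \eqref{exp2}.
\end{proof}

\subsection{Removing the fast and non-resonant terms}
Let $\Pi_c$ be the orthogonal projection, in the variable $v$, on the span of the $e_\beta$ such that $c_\beta=c$.

\begin{Prop}\label{average}
Let $f(z)$ and $h(z,z_*)$ be square integrable, with local $L^2$ norms decaying rapidly in the space variables. For each $\tau$, as $n\to\infty$,
$$
\int_0^\tau\zeta(f-\Pi_cf)\to0,\qquad\int_0^\tau\zz\big(h-(\Pi_c\otimes\Pi_c)h\big)\to0\qquad\text{in }L^1 .
$$
\end{Prop}

\begin{proof}
Both expressions are continuous in $L^2$, uniformly in $n$. It suffices to treat families of functions which span dense subspaces.

\smallskip\noindent
\underline{Step 1: one kinetic time step}. Let $a$ be a polynomial, $\varphi\in C_c^\infty$ and $\delta>0$. Multiply \eqref{exp2} by $n$, with the upper sign, $\tau=\delta/n^2$ and the first kernel in \eqref{R}. Let $n\to\infty$, then $\eta\to0$, then $s\to0$. Since $L_sa\to La$ in $L^2$, we obtain
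\begin{equation}\label{kin}
\zeta_{\delta/n^2}(\varphi a)-\zeta_0(\varphi a)+\int_0^\delta\zeta_{t/n^2}(\varphi La)\,dt-J\longrightarrow0\quad\text{in }L^2 ,
\end{equation}
where $J:=n\,m^+_{\delta/n^2}(\varphi,\Delta a)$ satisfies $\E J^2\le C\delta$. In particular $\limsup_n\|\zeta_{\delta/n^2}(\varphi a)-\zeta_0(\varphi a)\|_{L^2}$ tends to zero with $\delta$. By density, this remains true for all $a\in L^2$, and in particular for $La$. With $U:=\zeta(\varphi a)$, we can thus rewrite \eqref{kin} as
$$
U_{\delta/n^2}=U_0-\delta\,\zeta_0(\varphi La)+J+o(\delta).
$$
In this proof, $o(\delta)$ is a variable whose norm has a $\limsup_n$ of order $o(\delta)$ as $\delta\to0$.

Let $\tilde U,\tilde J$ be defined in the same way from $\tilde\varphi,\tilde a$. By Lemma~\ref{clt}, $\E[J\tilde J\,|\,Z_0]$ tends to $2\delta\la\varphi,\tilde\varphi\ra\la a,L\tilde a\ra$ in $L^1$. Let $\mathsf T$ be the transition operator over the time $\delta/n^2$. Multiplying the two expansions and using \eqref{wick}, we get in $L^1$
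\begin{equation}\label{cob}
\begin{aligned}
(1-\mathsf T)U&=\delta\,\zeta(\varphi La)+o(\delta),\\
(1-\mathsf T)(U\tilde U)&=\delta\,\zz(\varphi La\otimes\tilde\varphi\tilde a+\varphi a\otimes\tilde\varphi L\tilde a)+o(\delta).
\end{aligned}
\end{equation}

\noindent
\underline{Step 2: fast terms}. For any $\Xi\in L^2$, the variables $\Xi(Z_{\tau'+\delta/n^2})-\mathsf T\Xi(Z_{\tau'})$ are orthogonal when the times $\tau'$ differ by more than $\delta/n^2$. Hence $\int_0^\tau(1-\mathsf T)\Xi$ has $L^2$ norm at most $C\|\Xi\|_{L^2}/n$. Since $U$ and $U\tilde U$ are bounded in $L^2$ and $\delta$ is arbitrary, the time integrals of the two fields on the right of \eqref{cob} tend to zero.

Polynomials form a core for $L$, whose domain is $\{a:\la v\ra a\in L^2\}$. So the functions $La$ are dense in $(\ker L)^\perp$. Likewise the functions $La\otimes\tilde a+a\otimes L\tilde a$ span a dense subspace of $(\ker L\otimes\ker L)^\perp$. This proves the result when $f$ is orthogonal to $\ker L$ and $h$ is orthogonal to $\ker L\otimes\ker L$.

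\smallskip\noindent
\underline{Step 3: non-resonant terms}. We have
$$
\frac1n\frac d{d\tau}\zeta(\varphi e_\beta)=(c_\beta-c)\,\zeta(\varphi'e_\beta)+\zeta(\varphi'j_\beta).
$$
The time integral of the left-hand side is $O(1/n)$, and the last term is covered by Step~2. Derivatives are dense in $L^2(\R)$, so this settles the case $f=\phi(X)e_\beta$ with $c_\beta\ne c$.

In the same way, differentiate $\zeta(\varphi e_\beta)\zeta(\tilde\varphi e_\gamma)$ and use \eqref{wick}, whose constant terms cancel. We obtain the result for
$$
h=\big[\big((c_\beta-c)\d_X+(c_\gamma-c)\d_{X_*}\big)(\varphi\otimes\tilde\varphi)\big]\,e_\beta\otimes e_\gamma .
$$
If $(c_\beta,c_\gamma)\ne(c,c)$, the Fourier transform shows that the functions in brackets span a dense subspace of $L^2(\R^2)$.
\end{proof}

\section{Asymptotics of the principal term}\label{principal}

We now prove Proposition~\ref{kpz}. The index $\alpha$ is omitted when a single mode is involved.

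\subsection{Tightness}
Apply \eqref{exp1} with $s=s_0$, $a=\chi^{s_0}$ and the first kernel in \eqref{R}, with $\phi=\varphi'$. By \eqref{cons}, the process
$$
B_\tau:=Y^n_\tau(\varphi)-Y^n_0(\varphi)-\tfrac12(m^+_\tau+m^-_\tau)(\varphi',q_n)
$$
satisfies $\E B_\tau^2\le C\tau^2/\eta+C\eta(\tau+n^{-2})$. Choosing $\eta=\min(1,\sqrt\tau)$ gives $\E B_\tau^2\le C\tau^{3/2}$ for $n^{-2}\le\tau\le T$. The increments of $B$ are stationary. By Kolmogorov's criterion, the linear interpolation of $B$ on the grid $n^{-2}\Z$ is tight.

By Lemma~\ref{clt} and \eqref{mbound}, the two martingales are tight with continuous limits. The interpolation of $Y^n(\varphi)$ is therefore tight. By \eqref{cons}, the oscillation of $Y^n(\varphi)$ on one cell of the grid has fourth moment $O(n^{-4})$, and there are $O(n^2)$ cells. Hence $Y^n(\varphi)$ is tight in $C([0,T])$.

By Mitoma's theorem \cite{Mi}, we can extract a subsequence along which the $\cS'$-valued processes $Y^n_\alpha$ and $\varphi\mapsto m^\pm(\varphi',\Delta\chi_\alpha)$ converge jointly, for all $T$. We denote their limits by $Y_\alpha$ and $M^\pm_\alpha$.

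\subsection{Identification of the limit}
We use the following result of Gubinelli and Perkowski \cite[Theorem 2.4 and Remark 2.7]{GP}.

\begin{Thm}[{\bf Uniqueness of energy solutions}, \cite{GP}]\label{GPthm}
Let $(Y,\mathcal A)$ have paths in $C(\R_+;\cS'(\R))$, and assume the following for all $\varphi\in\cS(\R)$.

{\rm(i)} Each $Y_\tau$ is a standard white noise.

{\rm(ii)} $\mathcal A(\varphi)$ starts at zero and has zero quadratic variation, and
$$M_\tau(\varphi):=Y_\tau(\varphi)-Y_0(\varphi)-D\int_0^\tau Y(\varphi'')-\mathcal A_\tau(\varphi)$$
is a continuous martingale with bracket $2D\tau\|\varphi'\|^2$.

{\rm(iii)} For every $T$, the pair $(Y_{T-\tau},\mathcal A_{T-\tau}-\mathcal A_T)$ satisfies {\rm(ii)} in its own filtration.

{\rm(iv)} $\mathcal A_\tau(\varphi)=\lambda\lim_{\eta\to0}\int_0^\tau\int\varphi'\,(Y*\rho_\eta)^2dX$ in probability.

\noindent
Then $Y$ is the stationary solution of \eqref{SBE} with coefficients $D,\lambda$, in the Cole--Hopf sense if $\lambda\neq0$, driven by the noise defined by $M$. In particular $Y$ is a function of $Y_0$ and $M$.
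\end{Thm}

The central limit theorem for Poisson processes gives (i), and shows that the five initial fields are independent. By Lemma~\ref{clt} and \eqref{mbound}, $M^+_\alpha(\varphi)$ is a Brownian motion with variance $2D_\alpha\tau\|\varphi'\|^2$. The uniform $L^2$ bound implies that it is a martingale in the filtration generated by all the $Y_\beta$ and $M_\beta^+$. The same holds for $M_\alpha^-$ in reversed time.

The five processes $M^+_\alpha$ are independent. For different speeds this is part of Lemma~\ref{clt}. For distinct $\alpha,\beta\in\{0,1,2\}$, the reflections $w_k\mapsto-w_k$ give
\begin{equation}\label{orth}
\la\Delta\chi_\alpha,\Delta\chi_\beta\ra_*=2\la\chi_\alpha,j_\beta\ra=0 .
\end{equation}

Define
$$
\mathcal A^\pm_\tau(\varphi):=Y_\tau(\varphi)-Y_0(\varphi)\mp D\int_0^\tau Y(\varphi'')-M^\pm_\tau(\varphi).
$$
We apply \eqref{exp2} with $a=\chi^s$ and the second kernel in \eqref{R}, with $\phi=\varphi'$. Thus $\psi=\varphi_\eta'$, where $\varphi_\eta:=\varphi*\tilde\rho_\eta$, and the left-hand side is $Y^n_\tau(\varphi_\eta)-Y^n_0(\varphi_\eta)$. Proposition~\ref{average} allows us to project the two time integrals on the right.

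For the linear term, $\Pi_c((u-c)\chi^s)=\sum_{c_\beta=c}\la\chi^s,j_\beta\ra e_\beta$. As $s\to0$ this tends to $De$, by Lemma~\ref{Ls} and \eqref{orth}.

For the quadratic term, \eqref{proj} gives
$$
-\tfrac12(\Pi_c\otimes\Pi_c)H_s[\chi^s]=\tfrac12\sum_{c_\beta=c_\gamma=c}\la j,e_\beta e_\gamma\ra\,e_\beta\otimes e_\gamma=\lambda\,e\otimes e .
$$
Indeed, for a sound mode the sum has a single term. For $c=0$ all terms vanish, because $j$ is odd in $u$ and $e_\beta e_\gamma$ is even. Finally, by \eqref{wick} and $\int\varphi'=0$,
$$
\zz(R\,e\otimes e)=\int\varphi'\,(Y^n*\rho_\eta)^2dX+o(1)\quad\text{in }L^2 .
$$

Let $n\to\infty$ at fixed $s$ and $\eta$. By Fatou's lemma, \eqref{mbound} and Lemma~\ref{Ls},
\begin{equation}\label{energy}
\E\Big(\mathcal A^\pm_\tau(\varphi_\eta)-\lambda\int_0^\tau\!\!\int\varphi'\,(Y*\rho_\eta)^2dX\Big)^2\le\tau\big(\omega(s)+C_s\eta\big),
\end{equation}
where $\omega(s)\to0$ as $s\to0$. Let $\eta\to0$ and then $s\to0$. Since $\varphi_\eta\to\varphi$ in $\cS$, we find that $\mathcal A^+=\mathcal A^-=:\mathcal A$ and that (iv) holds.

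Repeat the argument with the first kernel in \eqref{R}, and bound the quadratic term by its $L^2$ norm. This gives
$$
\E\mathcal A_\tau(\varphi)^2\le\tau\big(\omega(s)+C_s\eta\big)+C_s\tau^2/\eta .
$$
Hence $\E\mathcal A_\tau(\varphi)^2=o(\tau)$ as $\tau\to0$. The increments of $\mathcal A$ are stationary, so its quadratic variation vanishes. Now (ii) is the definition of $\mathcal A^+$. The definition of $\mathcal A^-$ gives (iii), with the martingale $M^-_{T-\tau}-M^-_T$.

By Theorem~\ref{GPthm}, each $Y_\alpha$ solves \eqref{SBE} and is a function of $(Y_{\alpha,0},M^+_\alpha)$. These five pairs are independent, so Proposition~\ref{kpz} is proved. \qed

\section{Geometric estimates}\label{geom}

This section is devoted to the proof of Lemma~\ref{kernel}.

The billiard preserves the flux of the Liouville measure, which is $|\sigma_1|d\sigma d\theta$ on incoming and outgoing lines. In particular, tangencies and infinite sequences of reflections have measure zero. The flux through one sphere of the directions with first component less than $n^{-8}$ in absolute value is $O(n^{-8})$. This bounds the measure of the exceptional set. Time reversal gives $b_n(\sigma,\sigma')=b_n(-\sigma',-\sigma)$, and the central symmetry of the lattice gives $b_n(\sigma,\sigma')=b_n(-\sigma,-\sigma')$. The last property in \eqref{bn} holds by definition.

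Fix $\sigma$, and a sequence of balls with centers $(0,\kappa\nu_0),\dots,(0,\kappa\nu_k)$, where $\nu_0=0$ and $\nu_l\ne\nu_{l-1}$. Consider the incoming lines which hit exactly these balls in this order. We parametrize them by the plane $\sigma^\perp$, whose area element is $|\sigma_1|d\theta$.

On this set of lines, the outgoing direction $\sigma'$ is injective. Indeed, at the reflection points, the convex function
$$
(p_0,\dots,p_k)\mapsto\sigma\cdot p_0+\sum_{l=1}^k|p_l-p_{l-1}|-\sigma'\cdot p_k
$$
has a gradient in each $p_l$ which is a positive multiple of the inner normal. These points therefore form its unique minimizer on the product of the closed balls.

To bound the Jacobian we follow the curvature matrix $\mathsf B\ge0$ of the wave front, which is initially zero (see for instance \cite{BCST}). A reflection with angle of incidence $\vartheta$ preserves the area of the front. It adds to $\mathsf B$ a symmetric matrix with eigenvalues $2\cos\vartheta$ and $2/\cos\vartheta$, so that $\det\mathsf B\ge4$ afterwards. A subsequent flight of length $\ell$ multiplies the area by $\det(1+\ell\mathsf B)\ge4\ell^2$. The Jacobian of the outgoing direction is the total area factor times the final $\det\mathsf B$. The $l$-th flight has length at least $\kappa|\nu_l-\nu_{l-1}|/2$, so the Jacobian is at least
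$$
4\prod_{l=1}^k\big(n|\nu_l-\nu_{l-1}|^2\big),
$$
and it equals $4$ when $k=0$. This proves that $\theta\mapsto\sigma'$ is a local analytic diffeomorphism.

The flights between reflections stay in a slab of thickness $2$. On a non-exceptional trajectory their length is thus at most $2n^8$. Summing the inverse Jacobians over all sequences of balls, we get
$$
b_n\le\frac14\sum_{k\ge0}\Big(\sum_{0<|\nu|\le3n^8}\frac1{n|\nu|^2}\Big)^k\le\frac14+C\frac{\log n}n .
$$

Finally, let $|\sigma_1|,|\sigma_1'|\ge4/\kappa$, and consider the trajectory from $\sigma$ to $\sigma'$ with one reflection on the ball at the origin. Its two half-lines leave the slab within distance $1+\kappa/2<\kappa-1$ of the origin, so they meet no other ball. Hence $b_n\ge1/4$. \qed

\section{Equidistribution of the phases}\label{equi}

We prove Proposition~\ref{markov}. We return to the variables $(x,t)$, with $t\le t_0:=n^2T$, and $\kappa$ is fixed throughout.

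\subsection{Histories}
We realize the Markov gas with independent uniform phases $\theta_1,\theta_2,\dots$, one for each crossing. A {\it flight} is a maximal piece of the trajectory of one particle without deflection.

Let $\mathcal G$ be the event that no crossing is exceptional and that no particle covers a total longitudinal distance $n^3/2$ or more. By \eqref{campbell} and Lemma~\ref{kernel}, the mean number of exceptional crossings is $O(n^{-2})$. By stationarity and Jensen's inequality, the mean number of particles which travel that far is at most $Cn^4(2T/n)^6$. Hence
\begin{equation}\label{good}
\mathbb P(\mathcal G^c)\le C_Tn^{-2}.
\end{equation}
On $\mathcal G$, two flights cross at most once, and two flights born at the same deflection do not meet again. This is why the tube is taken so long. Repeated crossings of two flights would have phases in arithmetic progression, and would create memory effects as in the periodic Lorentz gas \cite{MS}.

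A {\it history} consists of the number $N$ of particles and the ordered list of the $K$ crossings in $[0,t_0]$. For the $k$-th crossing it records the pair $(i_k,j_k)$, the number of turns around the circle separating their lifted positions, and the sequence of balls hit, up to translation. Up to a null set, $\mathcal G$ is a countable disjoint union of open sets $\mathcal U$ of parameters $(x,v,\theta)$, one for each history. Here $(x,v)$ are the initial data and $\theta=(\theta_1,\dots,\theta_K)$. On $\mathcal U$ the crossing times are distinct and lie in $(0,t_0)$. The law of the parameters is the Poisson law of $(x,v)$ times $n^{-K}d\theta$.

Fix a history. Write $\theta=(\theta_{\rm d},\theta_{\rm p})$ for the phases of the deflections and of the passages without deflection. The trajectories depend only on $(x,v,\theta_{\rm d})$, and we denote by $\mathcal U'$ the projection of $\mathcal U$ on these variables. Let $t_k$ be the time of the $k$-th crossing and
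$$
\Phi_k:=\int_0^{t_k}\big(w_{i_k}(t)-w_{j_k}(t)\big)\,dt\in\R^2 .
$$
This is an analytic function on $\mathcal U'$, and it involves only the phases of earlier deflections. By Lemma~\ref{kernel}, we may use the outgoing directions $\sigma'$ in place of $\theta_{\rm d}$ as local coordinates.

\subsection{Two non-degeneracy lemmas}

\begin{Lem}\label{submersion}
The map $\Phi_{\rm d}$, made of the $\Phi_k$ associated with deflections, is a submersion on $\mathcal U'$.
\end{Lem}

\begin{proof}
Lift the trajectories to broken lines in $\R^3$, with zero initial transverse positions, and freeze their endpoints at times $0$ and $t_0$. To each deflection $k$ we attach an unknown point $(t_k,Q_k)\in\R\times\R^3$ for the particle $i_k$. The particle $j_k$ is placed at the same time at $Q_k-(\ell_k,o_k)$. Here $\ell_k\in n^3\Z$ is given by the history and $o_k\in\R^2$ is a parameter.

Consider the action, that is the sum over all flights of $|Q-Q^0|^2/(2(t-t^0))$, where $(t^0,Q^0)$ and $(t,Q)$ are the ends of the flight. Its critical points are the broken lines which conserve momentum and energy at each deflection. The given trajectory is one of them, with $o=\Phi_{\rm d}$. The contribution to the Hessian of a flight with velocity $v$ is
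$$
\frac{|(\delta Q-\delta Q^0)-v(\delta t-\delta t^0)|^2}{t-t^0}.
$$
Suppose that all these terms vanish. At the first deflection $\delta Q=v_i\delta t=v_j\delta t$ with $v_i\ne v_j$, so that $\delta t=0$ and $\delta Q=0$. By induction in time, all variations vanish. The Hessian is thus positive definite.

By the implicit function theorem, the critical point depends smoothly on $o$. So do its initial velocities and its outgoing directions. This provides a smooth local right inverse of $\Phi_{\rm d}$ through the given point.
\end{proof}

\begin{Lem}\label{poles}
If $\xi=(\xi_k)\in(\R^2)^K$ is nonzero, then $\xi\cdot\Phi=\sum_k\xi_k\cdot\Phi_k$ has a nonzero gradient almost everywhere on $\mathcal U'$.
\end{Lem}

\begin{proof}
Otherwise, by analyticity, $\xi\cdot\Phi$ is constant on an open set. The velocities of the Markov gas have a density at each rational time. We can therefore choose a point of this open set at which, between any two consecutive crossings, the $u_i$ are distinct and $u_i+u_j\ne u_l+u_{l'}$ whenever $i\neq j$ and $l,l'\notin\{i,j\}$.

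Call a crossing $k$ {\it active} if $\xi_k\ne0$. Note that $\Phi_k$ is determined by the straight lines which carry its two flights.

Suppose first that some flight involved in an active crossing starts at a deflection. Consider the latest such deflection, and let $t_*$ be its time. Its two outgoing flights have velocities $V\pm b\sigma'$, with $b>0$. We vary $\sigma'=(z,\sigma^\perp)$ and keep the other coordinates fixed.

Only the active crossings $k$ involving one of these two flights are affected. The other flight in such a crossing started before $t_*$, so it does not move. Let $(u^k,w^k)$ be its velocity and $\epsilon_k=\pm1$ the sign of the outgoing flight concerned. Then
$$
t_k-t_*=\frac{d_k}{V_1+\epsilon_kbz-u^k},
$$
where $d_k\ne0$ does not depend on $\sigma'$. Up to a sign and an additive constant, $\Phi_k$ equals $(V^\perp+\epsilon_kb\sigma^\perp-w^k)(t_k-t_*)$. Hence $\xi\cdot\Phi$ is the sum of a function of $z$ and of $\sigma^\perp\cdot\beta(z)$, where
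$$
\beta(z)=\sum_k\frac{\pm\,b\,d_k\,\xi_k}{V_1+\epsilon_kbz-u^k}.
$$
For fixed $z$, the vector $\sigma^\perp$ describes an arc of a circle. Thus $\beta$ vanishes on an interval.

Each pair of flights occurs at most once in this sum. By the choice of the point, the poles $\epsilon_k(u^k-V_1)/b$ are distinct. All the $\xi_k$ in the sum must then vanish. This is a contradiction, since the sum is not empty.

If all the flights involved in active crossings start at time zero, we vary the initial velocity $(u,w)$ of one of them. The coefficient of $w$ in $\xi\cdot\Phi$ is $\sum_k\pm d_k\xi_k/(u-u^k)$, and we conclude in the same way.
\end{proof}

\subsection{Proof of Proposition~\ref{markov}}
Set $\vartheta_i:=y_i(0)/\eps\in\T_\kappa$. As $\eps\to0$, the initial law of the spheres converges in total variation to the Poisson law of $(x,v)$ with independent uniform $\vartheta_i$. We may use the latter.

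Consider an isolated encounter of two spheres, and let $t_k$ be the time at which their incoming lines have the same longitudinal coordinate. The center of mass moves freely and the relative motion is the billiard of Section~\ref{strategy}. The outgoing lines are therefore obtained by changing the velocities at time $t_k$ and translating the two positions by $\pm\eps S_k$. Here $S_k$ is a smooth function of the incoming velocities and of the phase, it does not depend on $\eps$, and it vanishes if there is no deflection.

Let $(x,v,\theta)$ range over a compact subset of $\mathcal U$. Build broken lines with these rules, treating the $\theta_k$ as free parameters. For small $\eps$, they have the prescribed history and stay within $O(\eps)$ of the Markov trajectories in the longitudinal direction. Given the velocities, the times $t_k$ are affine in $x$ and in the vectors $\eps S_l$. It follows that the phase of the two lines at the $k$-th crossing is exactly
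$$
\vartheta_{i_k}-\vartheta_{j_k}+\eps^{-1}\Phi_k+\Psi_k ,
$$
where $\Psi_k$ is smooth on $\mathcal U'$, independent of $\eps$, and involves only earlier phases. Consequently, if
\begin{equation}\label{cong}
\theta_k=\vartheta_{i_k}-\vartheta_{j_k}+\eps^{-1}\Phi_k+\Psi_k\quad\text{in }\T_\kappa,\qquad1\le k\le K,
\end{equation}
then these lines are the true trajectories of the spheres, outside time intervals of length $O(\eps)$ around the $t_k$. During an encounter, $e_\alpha(v_i)+e_\alpha(v_j)$ is constant. So in that case $Y^{\eps,\kappa}$ is within $O(\eps)$, uniformly in time, of the path $Y^n$ with parameters $(x,v,\theta)$.

The system \eqref{cong} is triangular. It has at most one solution $\theta$ for given $(x,v,\vartheta)$. We claim that, for $F\in C_c^\infty(\mathcal U)$ and any $\vartheta$,
\begin{equation}\label{weyl}
\int F\prod_{k=1}^K\delta_{\T_\kappa}\big(\theta_k-\vartheta_{i_k}+\vartheta_{j_k}-\eps^{-1}\Phi_k-\Psi_k\big)\,dx\,dv\,d\theta\ \longrightarrow\ n^{-K}\int F\,dx\,dv\,d\theta .
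\end{equation}
The left-hand side is bounded by a constant times $\sup|F|$. Expanding $F$ in a Fourier series in $\theta_{\rm p}$, it is enough to treat one term $F'(x,v,\theta_{\rm d})e^{i\xi_{\rm p}\cdot\theta_{\rm p}}$, with $F'\in C_c^\infty(\mathcal U')$.

Integrate in $\theta_{\rm p}$, and expand the remaining Dirac masses in Fourier series. This is legitimate because their arguments form a submersion, by triangularity. Up to the normalizing factor of these series and to constants of modulus one, we obtain
$$
\sum_{\xi_{\rm d}}\int F'\exp i\big(\eps^{-1}\xi\cdot\Phi+\xi\cdot\Psi-\xi_{\rm d}\cdot\theta_{\rm d}\big)\,dx\,dv\,d\theta_{\rm d},
$$
where $\xi=(\xi_{\rm d},\xi_{\rm p})$ has components in $(2\pi/\kappa)\Z^2$.

By Lemma~\ref{submersion}, if $|\xi_{\rm d}|\ge C(1+|\xi_{\rm p}|)$ and $\eps$ is small, the exponent has a gradient of size at least $|\xi_{\rm d}|/(C\eps)$. Its higher derivatives are $O(|\xi_{\rm d}|/\eps)$. Repeated integration by parts shows that the sum of these terms tends to zero. Finitely many terms remain. Those with $\xi\ne0$ tend to zero by Lemma~\ref{poles} and the Riemann--Lebesgue lemma. The term $\xi=0$ gives the right-hand side of \eqref{weyl}, and the claim is proved.

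To conclude, take finitely many histories, with cutoff functions in $C_c^\infty(\mathcal U)$ whose total mass is arbitrarily close to $\mathbb P(\mathcal G)$. For small $\eps$, the corresponding sets of initial data of the spheres are disjoint, since the true trajectory determines its history. The path $Y^n$ is a continuous function of $(x,v,\theta)$. By \eqref{weyl} and dominated convergence in $\vartheta$, the part of the law of $Y^{\eps,\kappa}$ selected by these cutoffs converges weakly to the corresponding part of the law of $Y^n$. The remaining mass is controlled by \eqref{good}. This proves Proposition~\ref{markov}, and with it Theorem~\ref{main}. \qed

\end{document}
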